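\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\core}{^{\mathrm{core}}}
\newcommand{\reg}{^{\mathrm{reg}}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{Quantized Blow-up Rates in the Fokker--Planck Equation for Bosons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kaniadakis--Quarati equation describes a gas of bosons coupled to a heat bath. In three dimensions its solutions can blow up in finite time, which signals the onset of Bose--Einstein condensation. We classify these singularities. Near the blow-up point every solution is asymptotic to a Bose--Einstein distribution whose chemical potential vanishes like $(T-t)^{2k}$, for some integer $k\ge1$. Every $k$ occurs, and $k=1$ on an open and dense set of the data that blow up. This proves the law predicted by Sopik, Sire and Chavanis in 2006, and identifies all exceptions to it. No symmetry, monotonicity or smallness is assumed. The proof compares the solution with a flow that has no boundary condition at zero velocity and is free to lose mass there.
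\end{abstract}
\maketitle

\section{Introduction.}

A homogeneous gas of free bosons in contact with a heat bath relaxes through friction and diffusion in velocity. Bose statistics enhance the friction wherever the occupation number is large. Kaniadakis and Quarati~\cite{KQ} modeled this by the equation
\begin{equation}\label{e:KQ}
\partial_tf=\nabla\cdot\bigl(\nabla f+vf(1+f)\bigr),\qquad v\in\R^3,\ t>0 .
\end{equation}
We write $f_t(v)$ for the value of $f$ at $(t,v)$, and $r=|v|$. Bounded solutions conserve the mass $N(f_t)=\int f_t\,dv$. The equilibria are the Bose--Einstein distributions
\[
\hat f_\mu(v)=\frac1{e^{r^2/2+\mu}-1},\qquad\mu\ge0 .
\]
The largest of them, $f_c=\hat f_0$, behaves like $2/r^2$ at the origin and has finite mass. Excess mass is expected to condense at $v=0$, and Toscani~\cite{Toscani} proved that solutions can indeed become unbounded at a finite time~$T$.

Toscani argued by contradiction, and so obtained no description of the singularity. Sopik, Sire and Chavanis~\cite{SSC} had studied radial solutions by matched asymptotics and numerics. They predicted that $f_t$ resembles $\hat f_{\mu(t)}$ near the origin, with $\sqrt{\mu(t)}$ vanishing linearly. This gives $\|f_t\|_{L^\infty}\approx(T-t)^{-2}$, whereas scaling suggests $(T-t)^{-1}$. The nature of the blow-up and its profile are listed as open in~\cite[\S1]{CCLR}. To our knowledge the rate has not been determined for any solution, radial or not.

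In this paper we determine it for all solutions. Informally, our results are the following.
\begin{enumerate}
\item If $f$ blows up at time $T$, then $f_t\sim\hat f_{\mu(t)}$ near $(T,0)$, where $\mu(t)=\kappa(T-t)^{2k}$ and $k$ is a positive integer.
\item The predicted value $k=1$ is generic.
\item Every $k\ge2$ also occurs.
\end{enumerate}

The main idea has a parallel in the work of Ballew, Iyer, Levermore, Liu and Pego~\cite{BILLP} on the Kompaneets equation, which builds on~\cite{EHV}. They impose no boundary condition at zero energy, let the equation decide how many photons leave there, and read off the dynamics from the resulting loss formula. Equation~\eqref{e:KQ} loses no mass before time $T$, but a loss formula can still be used. Shortly before blow-up, $f$ is close to $f_c$ near the origin, except in a small \emph{core} where a mass $m(t)$ is missing. We fill in the core and evolve the result on $\R^3\setminus\{0\}$, with no boundary condition at the origin. This flow does exchange mass with the origin. We show that its loss equals the decrease of $m$, up to an error that is superlinear in the size of the core.

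The loss turns out to be holomorphic in time. So $m$ is well approximated by holomorphic functions at every scale, and we deduce that it vanishes at $T$ to a finite integer order. Since $N(f_c)-N(\hat f_\mu)\sim4\pi^2\sqrt{2\mu}$, the rates follow. We also adapt two tools from~\cite{BILLP}: stationary super-solutions with monotone flux, and the combination of $L^1$ contraction with LaSalle's principle.

The closest earlier work on~\eqref{e:KQ} is that of Hopf~\cite{Hopf}, who continued solutions past blow-up as measures. For radial data she proved convergence to equilibrium, a time-Lipschitz bound on the mass in balls, and the spatial profile $f_c+O(1/r)$ at singular times. Without symmetry she obtained the corresponding upper bound, and pointed to the lack of lower bounds as the main obstacle. A one-dimensional analog is treated in~\cite{CHR} and refined in~\cite{HopfThesis}, and simulations appear in~\cite{CHW}. In two dimensions there is no blow-up~\cite{CCLR}. We study only the first singular time, and do not consider continuation.

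Discrete families of rates are known for other parabolic equations; see~\cite{FHV,RaS} for a formal derivation and a construction. The complete classification closest to ours is due to Mizoguchi and Souplet~\cite{MS}, for the viscous Hamilton--Jacobi equation in one dimension. It relies on zero numbers and braid groups, which are not available without symmetry. Here a variant of the three-lines theorem excludes rates faster than every power.

\section{Main Results.}

\subsection{Solutions.}
Let $X$ be the space of continuous functions on $\R^3$ with $\|f\|_X=\sup(1+r)^4|f|<\infty$, and let $X_+$ be its nonnegative cone. The substitution $f_t(v)=e^{3t}g_s(e^tv)$, $2s=e^{2t}-1$, turns~\eqref{e:KQ} into
\begin{equation}\label{e:heat}
\partial_sg=\Delta g+\sqrt{1+2s}\,\nabla\cdot(xg^2),
\end{equation}
which is solved in $X$ by the usual contraction argument.

We use the standard local theory freely (cf.~\cite[\S4]{CCLR}, \cite[\S2]{Hopf}). Each $f_0\in X_+$ has a unique maximal solution on an interval $[0,T)$. It is locally bounded in $X$, and is smooth and positive for $t>0$ unless $f_0=0$. It conserves mass, and is unbounded if $T<\infty$. The time $T$ is lower semicontinuous in $f_0$, and before that time the solution depends continuously on $f_0$. The flow preserves order and is a contraction in~$L^1$.

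\subsection{Rate and Profile.}
Our main result describes every solution that blows up.

\begin{theorem}[Classification]\label{t:main}
Suppose $f_0\in X_+$ and $T<\infty$. There exist an integer $k\ge1$ and $\kappa>0$ such that, with $\mu(t)=\kappa(T-t)^{2k}$,
\[
\lim_{t\to T}\mu(t)\|f_t\|_{L^\infty}=1
\qquad\text{and}\qquad
\lim_{(t,v)\to(T,0)}\frac{f_t(v)}{\hat f_{\mu(t)}(v)}=1 .
\]
\end{theorem}

We call $k$ the \emph{order} of the blow-up. In the second limit no relation between $|v|$ and $T-t$ is imposed. In particular the final profile is asymptotic to $2/|v|^2$, however anisotropic the data may be.

\subsection{Which Orders Occur.}
The law of~\cite{SSC} is the case $k=1$. It is generic in two senses.

\begin{theorem}[Genericity]\label{t:generic}
\begin{enumerate}
\item Let $f_0,g_0\in X_+$ with $g_0\ne0$, and let $n\ge2$. The set of $\nu\ge0$ for which $f_0+\nu g_0$ blows up with order at least $n$ has Hausdorff dimension at most $1/n$.
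\item The data that blow up with order one contain an open subset of $X_+$ which is dense in $\{f_0\in X_+:T<\infty\}$.
\end{enumerate}
\end{theorem}

Nevertheless, no order can be removed from Theorem~\ref{t:main}.

\begin{theorem}[Existence]\label{t:exist}
For every integer $k\ge1$ there is a smooth, positive, radial $f_0\in X_+$ that blows up with order $k$.
\end{theorem}

\subsection*{Plan of this paper.}
Section~\ref{s:core} isolates the core and bounds its size. Section~\ref{s:loss} constructs the flow without a boundary condition and proves the loss formula (Proposition~\ref{p:loss}). Theorems~\ref{t:main}, \ref{t:generic} and~\ref{t:exist} are proved in Sections~\ref{s:class}, \ref{s:generic} and~\ref{s:exist} respectively.

\section{The Core.}\label{s:core}

Define
\[
\varphi=f_c-f,\qquad \theta=\ln\Bigl(1+\frac1f\Bigr)-\frac{r^2}2,\qquad
w=f_c(1+f_c)=\frac1{4\sinh^2(r^2/4)} .
\]
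Then $2r^{-2}-\frac12\le f_c\le2r^{-2}$. The function $\omega=r^4w$ decreases from $4$, and is at least $2$ for $r\le1$. Since $f=1/(e^{r^2/2+\theta}-1)$ is convex in $\theta$, we have
\begin{equation}\label{e:convex}
\varphi\le w\theta\qquad\text{and}\qquad\theta\le1/f .
\end{equation}
Equation~\eqref{e:KQ} can be written in either of the forms
\begin{align}
\partial_t\varphi&=\nabla\cdot\bigl(\nabla\varphi+v(1+f_c+f)\varphi\bigr)\qquad(v\ne0),\label{e:phi}\\
\partial_t\theta&=\Delta\theta-(1+2f)(v+\nabla\theta)\cdot\nabla\theta .\label{e:theta}
\end{align}

\subsection{Pointwise Bounds.}
The first lemma is essentially Hopf's upper bound~\cite{Hopf}. We give a short proof modeled on the super-solutions of~\cite{BILLP}.

\begin{lemma}\label{l:upper}
If $f_0\in X_+$ and $f_0\le f_c+\gamma\min\{r^{-1},r^{-4}\}$, then
\[
f_t\le f_c+a\min\{r^{-1},r^{-4}\}\qquad\text{for }t<\min\{T,\bar T\},
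\]
where $a$ depends only on $\gamma$ and $\bar T$.
\end{lemma}

\begin{proof}
A radial function $S$ is a super-solution if $r^2\partial_tS\ge\partial_rJ$, where $J=r^2\partial_rS+r^3S(1+S)$. The two super-solutions below are infinite at the origin, so comparison needs no condition there.

For $S_1=2r^{-2}+\Gamma r^{-3/2}$ with $\Gamma=(\gamma+2)e^{3t}$ we find
\[
r^2\partial_tS_1-\partial_rJ=\tfrac32\Gamma r^{1/2}+\tfrac54\Gamma r^{-3/2}-2\ge0 .
\]
Hence $f\le S_1$. For $S_2=f_c+w(br^3-b^2r^4)$ on $r\le1/(2b)$ we find
\[
J=\omega(3b-4b^2r)+\omega^2b^2r(1-br)^2,\qquad\partial_rJ\le b^2\omega(\omega-4)\le0 .
\]
If $b$ is large, then $S_2\ge f_c+b/r\ge f_0$, and $S_2\ge S_1$ at $r=1/(2b)$. Hence $f\le S_2\le f_c+4b/r$ for $r\le1/(2b)$.

Finally, $f$ is bounded for $r\ge1$. There $Ce^{Ct}r^{-4}$ is a super-solution of the linear equation $\partial_tu=\Delta u+(1+2f)v\cdot\nabla u+3(1+f)u$, which $f$ solves.
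\end{proof}

Accordingly, we set
\[
h=\frac2{r^2}+\frac ar-f\ge0,\qquad W(t,\rho)=\int_{B_\rho}h_t\,dv .
\]
For $r\le2$ we have $0\le h-\varphi\le C/r$ and $|\nabla(h-\varphi)|\le C/r^2$.

For $\rho\le1$ the functions $\rho^2f_{\rho^2t}(\rho v)$ are uniformly bounded on annuli, and solve uniformly parabolic equations. Interior regularity for~\eqref{e:KQ} and~\eqref{e:phi} therefore gives, for $|v|=\rho\le1$ and $t\ge2\rho^2$,
\begin{equation}\label{e:local}
|\partial_tf|\le\frac C{\rho^4},\qquad
\sum_{n\le2}\rho^n|\nabla^n\varphi_t(v)|\le\frac C{\rho^3}\sup_{t-2\rho^2\le s\le t}\int_{\rho/2\le r\le2\rho}|\varphi_s| .
\end{equation}
Applied to~\eqref{e:heat} on balls of fixed radius, it also gives
\begin{equation}\label{e:far}
|\nabla^n\varphi|\le Cr^{-4}\quad(n\le2),\qquad\text{for $r$ and $t$ bounded away from $0$.}
\end{equation}
The function $h$ solves~\eqref{e:phi} with an additional flux of size $O(r^{-2})$. So the parabolic Harnack inequality~\cite{AS} yields, for $\rho\le1$, $t\ge2\rho^2$ and $0<\eps<1$,
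\begin{equation}\label{e:harnack}
\sup_{\eps\rho\le r\le\rho}h_{t-\rho^2}\le C_\eps\Bigl(\inf_{r=\rho}h_t+\frac1\rho\Bigr).
\end{equation}

\subsection{A Regularity Criterion.}
We next show that a solution stays bounded as long as enough mass is missing near the origin. Constants in this subsection depend on $f$ only through $a$.

\begin{lemma}\label{l:criterion}
Given $c>0$, there exist $\rho_c,C_c>0$ with the following property. Suppose $\rho\le\rho_c$, and $W(t,r)\ge cr$ whenever $r\le\rho$, $t_0\le t\le t_0+\rho^2$ and $t<T$. Then $\|f_t\|_{L^\infty}\le C_c\rho^{-2}$ for all such $t$ with $t\ge t_0+\frac34\rho^2$.
\end{lemma}

\begin{proof}
For small $r$ we have $W(t,r)\le9\pi r$. Thus, with $\eps=c/(18\pi)$, the integral of $h$ over $B_r\setminus B_{\eps r}$ is at least $cr/2$. Let $t_1=t_0+\rho^2/2$. By~\eqref{e:harnack}, $\varphi\ge c'r^{-2}-Cr^{-1}$ for $r\le\rho/2$ and $t\ge t_1$. If $\rho_c$ is small, \eqref{e:convex} gives $\theta\ge c_1r^2$ on this set.

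Put $L=2/c_1$, $\delta=e^{-3L}/6$, $\mu=\delta(t-t_1)$ and $y=r^2/\mu$. The region $y\le L$ lies in $\{r\le\rho/2\}$. In it consider
\[
\Theta=\mu\psi(y),\qquad\psi(y)=1+\delta e^{3y}.
\]
Here $1\le\psi<2$, $3\delta\le\psi'\le\frac12$ and $\psi''=3\psi'$. We have $\Theta<\theta$ on $y=L$. The same holds for $t$ near $t_1$, because $\theta_{t_1}(0)>0$. At a first point of contact we would have $1+2f\le3/\mu$, and then~\eqref{e:theta} would give
\[
2\delta\ge\partial_t\Theta\ge\partial_t\theta\ge6\psi'+4y\psi''-12y\psi'\ge18\delta .
\]
So there is no contact, and $f\le1/\mu$ for $y\le L$. For $y\ge L$ use Lemma~\ref{l:upper}.
\end{proof}

\begin{lemma}\label{l:W}
\begin{enumerate}
\item Suppose $T<\infty$, $0<\tau\le T$ and $\sqrt\tau\le\rho\le\min\{L\sqrt\tau,\frac12\}$. Then $W(T-\tau,\rho)\le C_L\tau$.
\item Suppose $W(t,\rho)\ge c\rho$ and $t+2\rho^2<T$, with $\rho$ small in terms of $c$. Then $\|f_{t+2\rho^2}\|_{L^\infty}\le C_c\rho^{-2}$.
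\end{enumerate}
\end{lemma}

\begin{proof}
Let $M(t,r)=\int_{B_r}f_t$. By~\eqref{e:KQ} and Lemma~\ref{l:upper}, for $r\le1$,
\[
\partial_tM-\partial_r^2M=\int_{\partial B_r}f\Bigl(r+rf-\frac2r\Bigr)\le(r+a)\int_{\partial B_r}f\le C .
\]
Hence $\partial_tW\ge\partial_r^2W-C$. So $W+\frac C2r(2\rho-r)$ is a nonnegative super-solution of the heat equation on $0\le r\le2\rho$. At any time $t_0$ it is at least $W(t_0,\rho)$ on $[\rho,2\rho]$. Comparison with the Dirichlet problem gives
\[
W(t,r)\ge\Bigl(c_L\frac{W(t_0,\rho)}\rho-C\rho\Bigr)r
\qquad\text{for }r\le\rho,\quad\frac{\rho^2}{2L^2}\le t-t_0\le2\rho^2 .
\]
Together with Lemma~\ref{l:criterion}, this proves the second assertion.

For the first, take $t_0=T-\tau$. If the bracket were positive, Lemma~\ref{l:criterion} at a sufficiently small scale would bound $f$ up to time $T$. So the bracket is nonpositive.
\end{proof}

\subsection{Splitting off the Core.}\label{s:split}
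From now on we label time by $\tau=T_*-t$, and write $\varphi(\tau)$ for $\varphi_{T_*-\tau}$. The reference time $T_*$ is the blow-up time, except in Section~\ref{s:exist}. We also fix
\[
p=\tfrac{29}{28}.
\]
Let $K\ge1$ and $R\le(12K)^{-4}$. Let $\Lambda$ be a nondecreasing, $2K$-Lipschitz function of $\tau$ with values in $(0,R]$. We say that $\Lambda$ \emph{bounds the core} at time $\tau$ if
\begin{equation}\label{e:C}
r^2\varphi(\tau)\le\tfrac1{16}\qquad\text{for }\Lambda(\tau)\le r\le R .
\end{equation}

\begin{lemma}\label{l:barrier}
Let $\Theta=R^{-3/4}(\Lambda^2+r^{11/4})$. Suppose~\eqref{e:C} holds for $\tau_1\le\tau\le\tau_0$. Suppose also that $\theta\le\Theta$ on $\Lambda\le r\le R$ when $\tau=\tau_0$. Then for $\tau_1\le\tau\le\tau_0$ and $r\le2$,
\[
|\varphi|\le C\bigl(\min\{r^{-2},\Lambda^2r^{-4}\}+r^{-5/4}\bigr).
\]
\end{lemma}

\begin{proof}
In the region $\Lambda\le r\le R$ we have $r^2(1+2f)\ge\frac{31}8$ and $\theta\le1/f\le r^2$. So $\theta\le\Theta$ on its parabolic boundary. At a positive maximum of $\theta-\Theta$, the Lipschitz bound on $\Lambda$ and~\eqref{e:theta} would give
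\[
-4Kr\le R^{3/4}\partial_t\theta\le\tfrac{11}4\bigl(\tfrac{15}4-\tfrac{31}8\bigr)r^{3/4}=-\tfrac{11}{32}r^{3/4}.
\]
This contradicts $4KR^{1/4}\le\frac13$. Hence $\varphi\le w\Theta$ in the region. The remaining bounds follow from $-a/r\le\varphi\le2/r^2$.
\end{proof}

Fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
\varphi\core=\chi(r/\Lambda^{8/11})\,\varphi,\qquad\varphi\reg=\varphi-\varphi\core,\qquad
m(\tau)=\int\varphi\core(\tau)\,dv .
\]
If $\Lambda(\tau)^{8/11}\le r\le1$, then $\Lambda(\tau+2r^2)\le Cr^{11/8}$. Thus Lemma~\ref{l:barrier}, \eqref{e:local} and~\eqref{e:far} give, for $\tau\le\tau_0/2$ and $n\le2$,
\begin{equation}\label{e:S}
|\varphi\core|\le C\min\{r^{-2},\Lambda^2r^{-4}\},\qquad
|\nabla^n\varphi\reg|\le C\min\{r^{-5/4-n},r^{-4}\}.
\end{equation}
Since $\varphi\ge-a/r$, we also have $\|\varphi\core\|_{L^1}\le m+C\Lambda^{16/11}$. Combining this with~\eqref{e:S} and~\eqref{e:local} yields
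\begin{gather}
-C\Lambda^p\le m\le C\Lambda,\qquad
\Bigl|\int_{B_\rho}\varphi-m\Bigr|\le C\Bigl(\frac{\Lambda^2}\rho+\rho^{7/4}\Bigr),\label{e:m1}\\
r^2|\varphi(\tau)|\le\frac Cr\sup_{[\tau,\tau+2r^2]}\bigl(|m|+\Lambda^p\bigr)+Cr^{3/4}\qquad\text{for small }r.\label{e:m2}
\end{gather}

For a solution that blows up, $\Lambda$ can be chosen so that it is in turn controlled by~$m$.

\begin{proposition}\label{p:core}
Suppose $T_*=T<\infty$. There exist $K,R,\sigma_0$ and $\Lambda$ such that $\Lambda(\tau)\le K\tau$, \eqref{e:C} and~\eqref{e:S} hold for $0<\tau\le2\sigma_0$. Moreover
\begin{equation}\label{e:L}
\Lambda(\tau)\le C\sup_{(0,\tau^*]}|m|+C\Lambda(\sigma)^p
\qquad\text{if}\quad\tau+\frac{2\Lambda(\sigma)}{3K}\le\tau^*\le\sigma\le\sigma_0 .
\end{equation}
All constants depend only on upper bounds for $\|f_0\|_X$, $T$ and $1/T$.
\end{proposition}

\begin{proof}
Let $L\ge1$, and let $r$ and $\tau$ be small in terms of $L$. If $r\le L\sqrt\tau$, then Lemma~\ref{l:W} and~\eqref{e:local} give $r^2|\varphi(\tau)|\le C_L\tau/r$. If $r>L\sqrt\tau$, apply this estimate at $\tau'=r^2/L^2$ and use $|\partial_tf|\le Cr^{-4}$. The result is $r^2|\varphi(\tau)|\le C_Lr+C/L^2$. Choosing $L$ large, then $K$ large, and then $R$ small, we obtain
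\[
r^2|\varphi(\tau)|\le\tfrac1{32}\qquad\text{for }K\tau\le r\le R .
\]
Let $\tau_0=R/K$. For $\tau\le\tau_0$, let $\ell(\tau)$ be the largest $r\le R$ for which $\max_{|v|=r}r^2\varphi(\tau)\ge\frac1{16}$. Then $0<\ell(\tau)<K\tau$. Set
\[
\Lambda(\tau)=\max\Bigl\{K(2\tau-\tau_0),\ \sup_{\tau'\le\tau_0}\bigl[\ell(\tau')-2K(\tau'-\tau)_+\bigr]\Bigr\}.
\]
This function is nondecreasing and $2K$-Lipschitz, with $\ell\le\Lambda\le K\tau$ and $\Lambda(\tau_0)=R$. So Lemma~\ref{l:barrier} applies, and~\eqref{e:S} follows.

For~\eqref{e:L}, take $\sigma_0\le\tau_0/4$ small. In the supremum defining $\Lambda(\tau)$, the terms with $\tau'>\tau+\Lambda(\sigma)/(2K)$ are negative. Indeed, each is at most $\Lambda(\sigma)-2K(\min\{\tau',\sigma\}-\tau)$. For the other terms, \eqref{e:m2} with $r=\ell(\tau')$ gives
\[
\ell(\tau')\le C\sup_{[\tau',\,\tau'+2\ell(\tau')^2]}\bigl(|m|+\Lambda^p\bigr).
\]
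Since $2\ell(\tau')^2\le\Lambda(\sigma)/(6K)$, this proves~\eqref{e:L}.
\end{proof}

\section{The Flow Without a Boundary Condition.}\label{s:loss}

We first remove the linear drift, which obstructs analyticity in time. Let
\[
x=e^{-\tau}v,\qquad s=s(\tau)=\tfrac12e^{-2\tau},\qquad\xi(s,x)=-\tfrac12|v|^2\varphi(\tau,v).
\]
In this section $r=|x|$. In these variables both $\frac12|v|^2f-1$ and $Y=\frac12|v|^2f_c-1$ solve
\[
\partial_su=\Delta u-\frac{2u}{r^2}+\cD(u^2)+\frac{1+u}{2s},\qquad\text{where }\cD g=2\partial_r\Bigl(\frac gr\Bigr).
\]
Subtracting, we obtain, for $x\ne0$,
\begin{equation}\label{e:xi}
\partial_s\xi+A\xi=\cN(s,\xi):=\Bigl(1+\frac1{2s}\Bigr)\xi+\cD(2Y\xi+\xi^2),\qquad A=1-\Delta+\frac2{r^2}.
\end{equation}
Here $Y=q/(e^q-1)-1$ with $q=r^2/(4s)$. For complex $s$ near $\frac12$, the functions $Y$, $Y/r$ and $\partial_r(Y/r)$ are bounded in $x$ and holomorphic in $s$.

\subsection{Solutions in Complex Time.}
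If $V\in L^2_{\rm loc}(\R^3\setminus\{0\})$ and $V\ge3/(4r^2)$, then $-\Delta+V$ is essentially self-adjoint on $C_c^\infty(\R^3\setminus\{0\})$ \cite[Theorem~X.30]{RS}. This applies to $A$, and is the reason that no boundary condition is needed. Let $\|\cdot\|$ denote the $L^2$ norm, and let $\cH_\beta$ be the scale of spaces with norms $\|u\|_\beta=\|A^\beta u\|$. Put
\[
\alpha=\tfrac{49}{50},\qquad\mathsf M(u)=2\int\frac u{r^2}\,dx .
\]
With this notation $N(f)=N(f_c)+e^\tau\mathsf M(\xi)$.

\begin{lemma}\label{l:ineq}
We have $\|u\|_{L^\infty}+\|r^{-1/20}u\|_{L^\infty}\le C\|u\|_\alpha$, and
\begin{gather}
\|\cD(uu')\|\le C\|u\|_\alpha\|u'\|_\alpha,\qquad\|\cD g\|_{-\alpha}\le C\|r^{-1/20}g\|,\label{e:D}\\
|\mathsf M(u)|\le C\|u\|^{5/7}\|u\|_\alpha^{2/7}.\label{e:M}
\end{gather}
\end{lemma}

\begin{proof}
Let $Pu=|\nabla u|+|u|/r$. Clearly $\|Pu\|\le C\|u\|_{1/2}$. For $u\in C_c^\infty(\R^3\setminus\{0\})$, integration by parts gives
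\[
\operatorname{Re}\langle Au,u/r^2\rangle=\|u/r\|^2+\|\nabla u/r\|^2+\|u/r^2\|^2 .
\]
Hence $\|Pu/r\|+\|u\|_{H^2}\le C\|u\|_1$. Since $u(0)=0$, Morrey's inequality gives $|u|\le Cr^{1/2}\|u\|_1$. By density these bounds hold on $\cH_1$.

It follows that the four norms
\[
\|u\|_{L^\infty},\qquad\|r^{-1/20}u\|_{L^\infty},\qquad\|r^{-19/20}Pu\|,\qquad\|u/r^2\|_{L^1}
\]
are bounded by $C\|u\|^{1-\beta}\|u\|_1^\beta$, with $\beta=\frac34,\frac{31}{40},\frac{39}{40},\frac14$ respectively. The first bound is Agmon's inequality, and the next two follow from H\"older's. The last comes from optimizing $\rho^{3/2}\|u/r^2\|+\rho^{-1/2}\|u\|$ in $\rho$.

By a dyadic spectral decomposition, each norm is then bounded by $C\|u\|_{\beta'}$ for any $\beta'>\beta$. We take $\beta'=\alpha$ for the first three. For the last we take $\beta'=2\alpha/7$, which gives~\eqref{e:M}. Finally $|\cD(uu')|\le C(|u|Pu'+|u'|Pu)/r$ and $|\cD^*u|\le CPu/r$, which gives~\eqref{e:D}.
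\end{proof}

\begin{lemma}\label{l:flow}
Given $M>0$ and $\vartheta<\pi/2$, there is $\delta>0$ with the following property. If $s_0$ is real, $|s_0-\frac12|<\delta$ and $\|u_0\|_\alpha\le M$, then~\eqref{e:xi} has a unique mild solution $u$ with $u(s_0)=u_0$ on
\[
\Sigma(s_0)=\{s\in\mathbb C:|\arg(s-s_0)|\le\vartheta,\ |s-\tfrac12|\le\delta\}.
\]
It is continuous with values in $\cH_\alpha$, holomorphic in the interior, and satisfies $\|u\|_\alpha\le2\|u_0\|_\alpha$. It differs by $O(\|u_0\|_\alpha^2)$ in $\cH_\alpha$ from the solution of the linearized equation. Any two such solutions satisfy $\|u-u'\|\le2\|u_0-u_0'\|$.
\end{lemma}

\begin{proof}
By the spectral theorem, $\|A^\alpha e^{-\zeta A}\|\le C|\zeta|^{-\alpha}$ for $|\arg\zeta|\le\vartheta$. By~\eqref{e:D}, $\cN$ is a bounded quadratic polynomial from $\cH_\alpha$ to $L^2$, holomorphic in $s$. Consider the map
\[
u\mapsto e^{-(s-s_0)A}u_0+\int_{s_0}^se^{-(s-s')A}\cN(s',u(s'))\,ds',
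\]
where the integral is along a segment. It preserves holomorphy, and has Lipschitz constant $O(\delta^{1-\alpha})$ on the ball of radius $2\|u_0\|_\alpha$. This gives all assertions but the last. For that one, Lemma~\ref{l:ineq} shows $\|\cN(s,u)-\cN(s,u')\|_{-\alpha}\le C\|u-u'\|$, and we estimate the same formula in~$L^2$.
\end{proof}

If $s_1>s_0$ is real, the solution starting from $u(s_1)$ agrees with $u$ on $\Sigma(s_1)$. This holds for real $s$ by uniqueness, and then everywhere by analytic continuation.

\subsection{The Loss Formula.}
Fix $\eta=10^{-3}$. Taking $|\arg z|\le\pi$, define
\[
D_\sigma=\{z\in\mathbb C:|z|e^{\eta|\arg z|}\le\sigma\}.
\]
This set contains $[0,\sigma]$ and the disc $|z|\le\sigma/2$. On it, $\operatorname{Re}(\sigma-z)\ge\frac12\sigma\eta|\arg z|\ge\frac\eta2|\operatorname{Im}z|$. Also $s(z)-s(\sigma)=(\sigma-z)(1+O(\sigma))$. So for a fixed $\vartheta<\pi/2$ and all small $\sigma$ we have $s(D_\sigma)\subset\Sigma(s(\sigma))$.

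Suppose~\eqref{e:S} holds on an interval $I\subset(0,\sigma_0]$, and split $\xi=\xi\core+\xi\reg$ accordingly. Then
\begin{equation}\label{e:xisplit}
|\xi\core|\le C\min\{1,\Lambda^2/r^2\},\qquad\|\xi\reg\|_1\le C .
\end{equation}
We take $\sigma_0$ small in terms of the constant in~\eqref{e:S}. For $\sigma\in I$, let $u_\sigma$ be the solution from Lemma~\ref{l:flow} that equals $\xi\reg$ at time $s(\sigma)$. Define
\[
F_\sigma(z)=N(f_c)+e^z\,\mathsf M\bigl(u_\sigma(s(z))\bigr)-N(f_0),\qquad z\in D_\sigma .
\]
These functions are uniformly bounded, continuous, holomorphic in the interior, and real on the real axis. Since $f$ conserves mass, $F_\sigma(\sigma)=m(\sigma)$. Thus $F_\sigma(\tau)$ is $m(\sigma)$ minus the net mass that $u_\sigma$ has lost through the origin.

\begin{proposition}[Loss formula]\label{p:loss}
If $\tau\le\sigma$ belong to $I$, then
\[
|F_\sigma-F_\tau|\le C\Lambda(\sigma)^p\quad\text{on }D_\tau .
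\]
In particular $|m(\tau)-F_\sigma(\tau)|\le C\Lambda(\sigma)^p$.
\end{proposition}

\begin{proof}
The function $\xi$ solves~\eqref{e:xi} away from the origin. Moreover $\xi$ is continuous in time in $L^2$, and $\cN(s,\xi)$ is continuous in $\cH_{-\alpha}$ by~\eqref{e:D}. Since $C_c^\infty(\R^3\setminus\{0\})$ is dense in $\cH_1$, the equation holds in $\cH_{-1}$. So $\xi$ satisfies Duhamel's formula.

Let $g=\xi-u_\sigma$ on the real interval $[s(\sigma),s(\tau)]$. It is bounded, and initially $\|g\|\le C\Lambda(\sigma)^{3/2}$. Write
\[
\xi^2-u_\sigma^2=(\xi\reg+u_\sigma)g+\xi\core g .
\]
By~\eqref{e:xisplit} we have $\|r^{-1/20}\xi\core\|\le C\Lambda(\sigma)^{29/20}$. So Lemma~\ref{l:ineq} gives
\[
\|\cN(s,\xi)-\cN(s,u_\sigma)\|_{-\alpha}\le C\|g\|+C\Lambda(\sigma)^{29/20}.
\]
As $\sigma_0$ is small, Duhamel's formula yields $\|g\|\le C\Lambda(\sigma)^{29/20}$.

The same bound follows for $\|u_\sigma-u_\tau\|$ at time $s(\tau)$, and then on $\Sigma(s(\tau))$ by Lemma~\ref{l:flow}. Now apply~\eqref{e:M}, and note that $\frac{29}{20}\cdot\frac57=p$.
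\end{proof}

\section{Classification of Blow-up.}\label{s:class}

Throughout this section $T<\infty$, and $\Lambda$ is given by Proposition~\ref{p:core}. Define the positive nondecreasing function
\[
B(\sigma)=\Lambda(\sigma)+\sup_{\tau\le\sigma}\,\sup_{D_\tau}|F_\tau| .
\]

\subsection{Finite Order of Vanishing.}
A nonzero holomorphic function cannot vanish to infinite order at an interior point. We claim that the superlinear errors in Proposition~\ref{p:loss} do not destroy this property.

\begin{proposition}\label{p:finite}
There is $q<\infty$ such that $B(\sigma)$ is not $O(\sigma^q)$ as $\sigma\to0$.
\end{proposition}

The proof uses a three-circles inequality for the sets $D_\sigma$.

\begin{lemma}\label{l:three}
Let $G$ be continuous on $D_\sigma$ and holomorphic inside. Let $d>0$, $h_1<h_2$ and $0\le\beta\le1$. Suppose $|G|\le e^{-h_1}$ on $D_\sigma$, and $|G|\le e^{-h_2}$ on $D_{\sigma e^{-d}}$. Then
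\[
|G|\le e^{-h_1-\beta(h_2-h_1)}\quad\text{on }D_{\tau^*},\qquad\text{where }\tau^*=\sigma e^{-\beta d-\pi\eta\min\{d,1\}}.
\]
\end{lemma}

\begin{proof}
Write $z=\sigma e^{-x-iy}$ and $Z=x-\eta\operatorname{dist}(y,2\pi\mathbb Z)$. Then $z\in D_{\sigma e^{-c}}$ exactly when $Z\ge c$. On the strip $0\le Z\le d$, the function $U=d(\ln|G|+h_1)/(h_2-h_1)$ is subharmonic and nonpositive. On its boundary $U\le-Z$.

Fix a point $(x_0,y_0)$ of the strip, at which $Z=Z_0$. Throughout the strip we have $-Z\le-Z_0-(x-x_0)+\eta H$, for either of the harmonic functions
\[
H=\pi,\qquad H=\frac{(y-y_0)^2-(x-x_0)^2}d+\frac{5d}2 .
\]
For the second choice, note that $|x-x_0|\le d+\eta|y-y_0|$, which implies $H\ge|y-y_0|$. The Phragm\'en--Lindel\"of principle now gives $U(x_0,y_0)\le-Z_0+\pi\eta\min\{d,1\}$. This proves the claim in the strip. For $Z>d$ it follows from the hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:finite}]
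Suppose $B=O(\sigma^q)$ for every $q$. Let $b=\sqrt p$, and for large $i$ put
\[
x_i=\inf\{x:B(e^{-x})\le e^{-b^i}\},\qquad d_i=x_{i+1}-x_i\ge0 .
\]
Then $x_i\to\infty$ because $B>0$, and $x_i=o(b^i)$ by assumption. We claim that, with $d=d_i+d_{i+1}$,
\begin{equation}\label{e:di}
d_i\le\Bigl(\frac1{1+b}+\frac{C_1}{b^i}\Bigr)d+\pi\eta\min\{d,1\}+e^{-b^i/2}.
\end{equation}

We may assume $d>0$. Let $\sigma<e^{-x_i}$. Then $|F_\sigma|\le e^{-b^i}$ on $D_\sigma$, and $\Lambda(\sigma)^p\le e^{-b^{i+2}}$. Since $\sigma e^{-d}<e^{-x_{i+2}}$, Proposition~\ref{p:loss} gives $|F_\sigma|\le Ce^{-b^{i+2}}$ on $D_{\sigma e^{-d}}$. Apply Lemma~\ref{l:three} with $\beta=(1+b)^{-1}+C_1b^{-i}$. We obtain
\[
|F_\sigma|\le Ce^{-C_1(p-1)}e^{-b^{i+1}}\qquad\text{on }D_{\tau^*}.
\]
By Proposition~\ref{p:loss}, for large $i$ a bound of the same form holds for every $F_\tau$ with $\tau\le\tau^*$, and hence for $m$ on $(0,\tau^*]$. If $C_1$ is large, \eqref{e:L} then shows $B(\tau)\le e^{-b^{i+1}}$ for $0<\tau\le\tau^*-e^{-b^i}$. Consequently
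\[
\tau^*\le e^{-x_{i+1}}+e^{-b^i}\le e^{-x_{i+1}}(1+e^{-b^i/2}).
\]
Taking logarithms and letting $\sigma\to e^{-x_i}$ proves~\eqref{e:di}.

Since $\sum d_i=\infty$, we have $d_i\ge i^{-2}$ for arbitrarily large $i$. Note that $(1+b)^{-1}+\pi\eta<0.4988$. For such $i$, \eqref{e:di} therefore gives $d_i\le0.499(d_i+d_{i+1})$, that is, $d_{i+1}\ge\frac{501}{499}d_i$. By induction $d_i$ grows geometrically from then on.

Using this in~\eqref{e:di} gives $d_i\le((1+b)^{-1}+\eps_i)(d_i+d_{i+1})$ with $\sum\eps_i<\infty$. Hence $d_{i+1}\ge b(1-C\eps_i)d_i$, and so $d_i\ge cb^i$. This contradicts $x_i=o(b^i)$.
\end{proof}

\subsection{Quantization.}
We use Cauchy's estimates in the following form. Suppose $G$ is holomorphic and $|G|\le M$ on $D_\sigma$, and let $P_nG$ be its Taylor polynomial of degree $n-1$ at $0$. Then
\begin{equation}\label{e:cauchy}
|G^{(n)}(0)|\le C_nM\sigma^{-n},\qquad|G-P_nG|\le C_nM(|z|/\sigma)^n\quad\text{on }D_\sigma .
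\end{equation}

\begin{proposition}\label{p:quant}
There exist an integer $k\ge1$ and $c>0$ such that $m(\tau)\sim c\tau^k$ and $\Lambda(\tau)=O(\tau^k)$ as $\tau\to0$.
\end{proposition}

\begin{proof}
Suppose $\Lambda=O(\tau^q)$, as we know for $q=1$. Choose a non-integer $q'\in[\sqrt p\,q,pq]$, and let $n=\lceil q'\rceil$. Set $\sigma_i=2^{-i}\sigma_0$ and $G_i=F_{\sigma_{i+1}}-F_{\sigma_i}$. By Proposition~\ref{p:loss}, $|G_i|\le C\sigma_i^{q'}$ on $D_{\sigma_{i+1}}$. By~\eqref{e:cauchy}, the series $P=P_nF_{\sigma_0}+\sum_iP_nG_i$ converges to a polynomial of degree less than $q'$. On $D_{\sigma_j}$ we have
\[
|F_{\sigma_j}-P|\le C\sigma_j^n+C\sum_{i<j}\sigma_i^{q'}\Bigl(\frac{\sigma_j}{\sigma_i}\Bigr)^n+C\sum_{i\ge j}\sigma_i^{q'}\Bigl(\frac{\sigma_j}{\sigma_i}\Bigr)^{n-1}\le C\sigma_j^{q'}.
\]
Using Proposition~\ref{p:loss} once more, we get for every $\tau\le\sigma_0$
\begin{equation}\label{e:P}
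|F_\tau-P|\le C\tau^{q'}\text{ on }D_\tau,\qquad|m(\tau)-P(\tau)|\le C\tau^{q'}.
\end{equation}
Also, \eqref{e:L} with $\tau^*=\sigma=3\tau$ gives $\Lambda(\tau)\le C\sup_{(0,3\tau]}|m|+C\tau^{q'}$.

If $P=0$, then $B=O(\tau^{q'})$, and we repeat the argument with $q'$ in place of $q$. By Proposition~\ref{p:finite} this happens only finitely often. So eventually $P\ne0$. Let $cz^k$ be its lowest term. Then $m\sim c\tau^k$ and $\Lambda=O(\tau^k)$. The first inequalities in~\eqref{e:m1} force $k\ge1$ and $c>0$.
\end{proof}

\subsection{The Profile (Theorem~\ref{t:main}).}
It remains to show that the core is in equilibrium on its own time scale.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\rho=L\tau^k$, with $L$ large and fixed. For small $\tau$, Proposition~\ref{p:quant} and~\eqref{e:m1} give $W(T-\tau-2\rho^2,\rho)\ge c\tau^k/2$. By Lemma~\ref{l:W},
\begin{equation}\label{e:sup}
\|f_{T-\tau}\|_{L^\infty}\le C\tau^{-2k}.
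\end{equation}

Let $\lambda(t)=c(T-t)^k/(4\pi^2)$. Given $t_n\to T$, put $\lambda_n=\lambda(t_n)$ and
\[
U_n(s,y)=\lambda_n^2f_{t_n+\lambda_n^2s}(\lambda_ny).
\]
Note that $\lambda_n^2=o(T-t_n)$. By~\eqref{e:sup}, a subsequence converges locally smoothly on $\R\times\R^3$. The limit is a bounded solution $0\le U\le2/|y|^2$ of $\partial_sU=\Delta U+\nabla\cdot(yU^2)$. By~\eqref{e:S} and dominated convergence,
\[
\frac2{|y|^2}-U\le\frac C{|y|^4},\qquad\int\Bigl(\frac2{|y|^2}-U(s,y)\Bigr)dy=4\pi^2\quad\text{for all }s .
\]
The stationary solution $Q=2/(1+|y|^2)$ has the same properties. Thus $Z=U-Q$ has integral zero, obeys $|Z|\le C(1+|y|)^{-4}$, and solves
\[
\partial_sZ=\nabla\cdot\bigl(\nabla Z+y(U+Q)Z\bigr).
\]

The drift here is bounded, so the fundamental solution is strictly positive and preserves mass~\cite{Aronson}. Evolving $Z_+$ and $Z_-$ separately shows that $\|Z(s)\|_{L^1}$ decreases strictly as long as $Z(s)\ne0$ (cf.~\cite{OR}). Let $\nu$ be its limit as $s\to-\infty$. A subsequential limit of the translates $U(\cdot-n)$ is a solution of the same kind, for which this norm is identically $\nu$. Hence $\nu=0$, and $U=Q$.

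Set $\mu=\lambda^2/2$. We have shown that $f_t/\hat f_{\mu(t)}\to1$ uniformly on $r\le L\lambda(t)$, for every $L$. For $L\lambda\le r\le1$, both $r^2f_t/2$ and $r^2\hat f_\mu/2$ equal $1+O(L^{-2}+r^{3/4})$, by~\eqref{e:S}. This proves the second limit in the theorem, with $\kappa=c^2/(32\pi^4)$. The first follows from it and Lemma~\ref{l:upper}.
\end{proof}

\section{Genericity of the First Order.}\label{s:generic}

The motivation is simple. A fixed fraction of any added mass drifts into the core, while only a mass of order $\tau^k$ is missing there. So when $k\ge2$, a small addition advances the blow-up time by a disproportionate amount. A monotone function can behave this way only on a small set. Monotone families are used in a similar way for the obstacle problem in~\cite{FRS}.

Let $T(\nu)$ be the existence time for the data $f_0+\nu g_0$. It is nonincreasing and lower semicontinuous, and hence continuous from the right.

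\begin{lemma}\label{l:advance}
If $f_0+\nu g_0$ blows up with order at least $n$, then $\nu'-\nu\le C_\nu\,(T(\nu)-T(\nu'))^n$ for all $\nu'>\nu$ sufficiently close to $\nu$.
\end{lemma}

\begin{proof}
Let $f\le f'$ be the two solutions, and let $T$, $\Lambda$, $\varphi$ refer to $f$. The difference $g=f'-f$ solves $\partial_tg=\nabla\cdot(\nabla g+v(1+f+f')g)$. Fix $t_0<T$ close to $T$, and let $(t_0+T)/2<t_1<T(\nu')$. For $t_0\le t\le t_1$ define
\[
\rho^2=(T-t_1)^{4n/3}+\frac{t_1-t}2,\qquad
\zeta=1-C_1\int_t^{t_1}\rho^{-7/4},\qquad
\psi=\Bigl(\zeta-\frac{r^{5/2}}{\rho^{5/2}}\Bigr)_+ .
\]
Where $\psi>0$ we have $r\le\rho$, and so
\[
\partial_t\psi+\Delta\psi-(1+f+f')v\cdot\nabla\psi
\ge\frac{C_1}{\rho^{7/4}}+\frac{r^{1/2}}{\rho^{5/2}}\Bigl(\frac52r^2(1+2f)-\frac{75}8\Bigr).
\]
By~\eqref{e:C}, the bracket is positive for $\Lambda\le r\le R$. Since $\Lambda$ is Lipschitz and $O(\tau^n)$, we have $\Lambda(T-t)\le C\rho^{3/2}$. Thus the right side is nonnegative for $r\le\Lambda$ too, once $C_1$ is large. We choose $t_0$, independently of $t_1$, so that $\rho\le R$ and $\zeta\ge\frac12$.

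By Kato's inequality, $\int g\psi\,dv$ is nondecreasing. At time $t_0$, we have $\psi\ge\frac14$ on a ball independent of $t_1$. On that ball $g_{t_0}\ge c(\nu'-\nu)$ by the Harnack inequality, since the drift is locally bounded on $[0,t_0]$, uniformly in $\nu'$. At time $t_1$, Lemma~\ref{l:upper} for $f'$ and~\eqref{e:m1} give
\[
\int g\psi\le\int_{B_\rho}\Bigl(\varphi+\frac Cr\Bigr)\le C\bigl(\Lambda+\rho^{7/4}\bigr)\le C(T-t_1)^n .
\]
Now let $t_1\to T(\nu')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:generic}]
By Lemma~\ref{l:advance}, the set in the first assertion is a countable union of sets on which $|\nu-\nu'|\le C|T(\nu)-T(\nu')|^n$. Each of these is the image of a subset of $\R$ under a map that is H\"older with exponent $n$. So each has dimension at most $1/n$.

For the second assertion, suppose $f_0$ blows up, and take $g_0=(1+r)^{-4}$. There are arbitrarily small $\nu>0$ at which the order is one and $T(\nu)$ is continuous. We show that the order is one near $\bar f_0=f_0+\nu g_0$. Data within distance $\delta<\nu$ of $\bar f_0$ lie between $f_0+(\nu\pm\delta)g_0$. By comparison, the existence time is therefore continuous at $\bar f_0$ as a function on $X_+$.

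In particular, the constants in Propositions~\ref{p:core} and~\ref{p:loss} are uniform near $\bar f_0$. Use~\eqref{e:P} with $q=1$ and $q'=p$, and~\eqref{e:m1} with $\rho=\tau^{2/3}$. We get, with a uniform constant,
\[
\Bigl|\,c_1-\frac1\tau\int_{r\le\tau^{2/3}}(f_c-f_{T-\tau})\,dv\Bigr|\le C\tau^{p-1},\qquad\text{where }c_1=\lim_{\tau\to0}\frac{m(\tau)}\tau .
\]
For fixed $\tau$ the integral is continuous at $\bar f_0$ as a function of the data. Hence so is $c_1$. Since $c_1>0$ exactly when the order is one, the proof is complete.
\end{proof}

\section{Solutions of Every Order.}\label{s:exist}

We now prove Theorem~\ref{t:exist}. We perturb an equilibrium near $f_c$ so that the linearized loss fills the core to order $k$ at a prescribed time $T_*$. We then correct the $k$ lower Taylor coefficients by a topological argument, in the spirit of~\cite{MZ}.

The constants are chosen in the following order. The time $T_*\le1$ is a small absolute constant. Then $\delta$ is small and $H$ is large, depending on $k$. Next we choose the functions $\tilde\phi_j$ below, and finally $\eps$ is small.

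\subsection{The Initial Data.}
For $1\le j\le k$, let $E_j$ be the smooth even solution of
\[
E''+\Bigl(r\coth\frac{r^2}4-\frac2r\Bigr)E'+jE=0,\qquad E(0)=1 .
\]
The coefficient is $2/r$ plus a smooth odd function. At infinity it is $r-2/r$ up to an exponentially small error, so standard ODE asymptotics give $E_j^{(n)}=O(r^{-j-n})$.

Let $\phi_j=-E_j'/(4\pi r^2)$. This function has mass one, and $e^{-jt}\phi_j$ solves the linearization of~\eqref{e:KQ} at $f_c$ away from the origin. Also $r^2\phi_j\in\cH_1$, since $r^2\phi_j$ and $A(r^2\phi_j)$ lie in $L^2$. In the variables of Section~\ref{s:loss} it is therefore the mild solution of the linearization of~\eqref{e:xi}. By analytic continuation, its mass at the complex time $T_*-z$ is $e^{j(z-T_*)}$.

Let $\mathcal K_0=\{b\in\R^k:|b|\le\delta\}$, where $|\cdot|$ is the maximum norm. For $b\in\mathcal K_0$, define $\beta_0,\dots,\beta_k$ by the Vandermonde system
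\[
\Phi_b(z):=\sum_{j=0}^k\beta_je^{j(z-T_*)}=\sum_{n=0}^{k-1}b_nT_*^{k-n}z^n+z^k+O(z^{k+1}).
\]
Thus $\Phi_0=(e^z-1)^k$. Choose real radial $\tilde\phi_j\in C_c^\infty(\R^3\setminus\{0\})$ with $r^2(\tilde\phi_j-\phi_j)$ small in $\cH_1$. Set
\[
f_0=\hat f_\mu+\eps\sum_{j=1}^k\beta_j\tilde\phi_j,\qquad4\pi^2\sqrt{2\mu}=\eps\Phi_b(T_*),\qquad\Lambda(\tau)=H\eps\tau^k,
\]
and take $K=1$, $R=12^{-4}$. We call $b$ \emph{good up to $\sigma$} if the solution exists, and satisfies~\eqref{e:C}, for $\sigma\le\tau\le T_*$.

For small $\eps$ we have $f_0>0$, and Lemma~\ref{l:upper} applies with $\gamma=1$. Moreover
\begin{equation}\label{e:data}
\sum_{n\le4}r^n|\nabla^n\varphi_0|\le C\min\{r^{-2},\mu r^{-4}\}+\sqrt\eps\,(1+r)^{-8}
\end{equation}
with an absolute constant, and $\sqrt\mu\le C_k\Lambda(T_*)/H$. So every $b$ is good up to $T_*$. The initial condition in Lemma~\ref{l:barrier} holds with $\tau_0=T_*$, because $\theta_0=\mu$ off the supports of the $\tilde\phi_j$, and $\theta_0=O(\eps)$ on them.

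By~\eqref{e:data}, parabolic regularity holds up to the initial time. Thus~\eqref{e:far} holds for all $t\ge0$. For $t<2\rho^2$, the second estimate in~\eqref{e:local} holds once a multiple of the right side of~\eqref{e:data} is added. Consequently, if $b$ is good up to $\sigma$, then~\eqref{e:S} holds on all of $[\sigma,T_*]$ with an absolute constant. We take $T_*$ to be the corresponding $\sigma_0$ of Proposition~\ref{p:loss}. Estimate~\eqref{e:m2} also holds, with an extra term $C\mu/r^2$ when $\tau+2r^2>T_*$.

Next we compute $F_{T_*}$. We have $N(f_c)-N(\hat f_\mu)=\eps\Phi_b(T_*)+o(\eps)$. The contribution of $f_c-\hat f_\mu$ to $\xi\reg$ is $O(\eps^{3/2})$ in $L^2$. By Lemma~\ref{l:flow} and~\eqref{e:M}, it changes $\mathsf M(u_{T_*})$ by $O(\eps^{15/14})$. Linearizing the flow of the remaining part costs $O(\eps^2)$. So if the $\tilde\phi_j$ are accurate enough and $\eps$ is small,
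\begin{equation}\label{e:F0}
|F_{T_*}-\eps\Phi_b|\le\delta^2\eps\qquad\text{on }D_{T_*}.
\end{equation}

\subsection{Trapping.}
Let $\sigma_i=2^{-i}T_*$. If $b$ is good up to $\sigma_i$, define
\[
\Psi_i(b)=\Bigl(\frac{F_{\sigma_i}^{(n)}(0)}{n!\,\eps\,\sigma_i^{k-n}}\Bigr)_{0\le n<k}\in\R^k .
\]
By~\eqref{e:F0}, $\Psi_0(b)=b+O(\delta^2)$.

\begin{lemma}\label{l:trap}
If $b$ is good up to $\sigma_i$, and $|\Psi_j(b)|\le\delta$ for all $j\le i$, then $b$ is good up to $\sigma_{i+1}$. Moreover, on $[\sigma_{i+1},T_*]$,
\begin{equation}\label{e:trap}
\tfrac12\eps\tau^k\le m(\tau)\le C_k\eps\tau^k .
\end{equation}
\end{lemma}

\begin{proof}
Suppose $b$ is good up to some $\tau\in[\sigma_{j+1},\sigma_j]$, with $j\le i$. Then $|P_kF_{\sigma_j}(\tau)|\le C\delta\eps\tau^k$. To estimate the Taylor remainder, write $F_{\sigma_j}=F_{T_*}+\sum_{l<j}(F_{\sigma_{l+1}}-F_{\sigma_l})$. By~\eqref{e:F0}, \eqref{e:cauchy} and Proposition~\ref{p:loss},
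\[
|m(\tau)-\eps\Phi_0(\tau)|\le C\delta\eps\tau^k+C\sum_{l\le j}\Lambda(\sigma_l)^p\Bigl(\frac\tau{\sigma_l}\Bigr)^k\le C\bigl(\delta\eps+(H\eps)^p\bigr)\tau^k .
\]
This gives~\eqref{e:trap} for as long as $b$ is good. Before $\sigma_{i+1}$, goodness can be lost only if the solution blows up or equality is reached in~\eqref{e:C}. We exclude both.

Suppose the solution blows up at $T=T_*-\tau_1$, with $\tau_1\ge\sigma_{i+1}$, and $b$ is good until then. Let $\Lambda_1=\Lambda(\tau_1)$ and $\rho=L\Lambda_1$, where $L$ is large in terms of $H$. Comparison with the ODE $y'=3y(1+y)$ gives $T\ge c\mu\ge c'\rho^2$, with $c'$ independent of $\eps$ and $i$. At time $T-\min\{T,\rho^2\}$, we use~\eqref{e:m1}, \eqref{e:trap} and Lemma~\ref{l:W} to get
\[
\frac{\Lambda_1}{2H}-\frac{C\Lambda_1}L-C\rho^{7/4}\le W(\cdot,\rho)\le C'\rho^2 .
\]
This is false for small $\eps$.

To improve~\eqref{e:C}, fix a small $R_1$ with $4R_1^2\le T_*$. For $\Lambda\le r\le R_1$, \eqref{e:m2} and~\eqref{e:trap} give
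\[
r^2|\varphi|\le\frac{C\eps(\tau+2r^2)^k}r+Cr^{3/4}+\frac C{H^2}\le\frac CH+CR_1^{3/4}\le\frac1{32}.
\]
For $R_1\le r\le R$ we use the $L^1$ contraction, which shows $\|f_t-\hat f_\mu\|_{L^1}=O(\eps)$. Hence $\|\varphi\|_{L^1}=O(\eps)$, and~\eqref{e:local} with~\eqref{e:data} gives $r^2|\varphi|=O(\sqrt\eps)$. So equality is never reached in~\eqref{e:C}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exist}]
Define $\mathcal K_{i+1}=\{b\in\mathcal K_i:|\Psi_i(b)|\le\delta\}$ inductively. By Lemma~\ref{l:trap}, $\Psi_{i+1}$ is defined on $\mathcal K_{i+1}$. It is continuous there by continuous dependence, Lemma~\ref{l:flow} and~\eqref{e:M}. So all the $\mathcal K_i$ are compact.

Let $Q=\operatorname{diag}(2^{k-n})_{0\le n<k}$, so that $|Q^{-1}|\le\frac12$. By Proposition~\ref{p:loss} and~\eqref{e:cauchy}, the error $e_i=\Psi_{i+1}-Q\Psi_i$ satisfies
\[
|e_i|\le CH^p\eps^{p-1}\le\delta/2\qquad\text{on }\mathcal K_{i+1}.
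\]
Extend $e_i$ continuously to $\mathcal K_0$ with the same bound, taking $e_i=0$ if $\mathcal K_{i+1}$ is empty. The map
\[
b\mapsto b-\Psi_0(b)-\sum_{j\ge0}Q^{-j-1}e_j(b)
\]
sends $\mathcal K_0$ into itself. By Brouwer's theorem it has a fixed point $b$.

We claim that $b\in\mathcal K_i$ and $\Psi_i(b)=-\sum_{j\ge i}Q^{i-j-1}e_j(b)$ for every $i$. For $i=0$ this is the fixed point equation. If it holds for $i$, then $|\Psi_i(b)|\le\delta/2$. So $b\in\mathcal K_{i+1}$, and the formula for $i+1$ follows.

Thus the solution exists on $[0,T_*)$, and satisfies~\eqref{e:C} and~\eqref{e:trap} throughout. Evaluating~\eqref{e:C} at $r=\Lambda(\tau)$ gives $\|f_{T_*-\tau}\|_{L^\infty}\ge c\tau^{-2k}$, so $T=T_*$. The matching upper bound follows from~\eqref{e:trap} exactly as in~\eqref{e:sup}. Hence the order is~$k$.
\end{proof}

\end{document}
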